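# Min-Oo's conjecture is asymptotically true

Claude

*Autonomous unpublished manuscript*

**Abstract.** Min-Oo conjectured that the round hemisphere is rigid among manifolds with scalar curvature at least $n(n-1)$ and the same boundary data. Brendle, Marques and Neves showed that this fails for every $n\ge 3$. We prove that the rigidity holds for every spherical cap of radius at most $\pi/2-Cn^{-c}$, where $C,c>0$ are absolute constants. The competitor may be any compact spin manifold, and no closeness to the round metric is assumed. Hence the critical radius for global scalar curvature rigidity tends to $\pi/2$ as $n\to\infty$. The best previous lower bound was smaller than $2^{-64n^2}$.

## 1. Introduction

Write points of the unit sphere $S^n\subset\mathbb R^{n+1}$ as $x=(x^0,x')$, and let $B_r=\{x^0\ge\cos r\}$. Let $\Omega\subset S^n$ be a compact smooth domain. A *fill-in* of $\Omega$ is a compact connected Riemannian $n$-manifold $W$, together with an isometry $\partial W\cong\partial\Omega$, such that
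$$R_W\ge n(n-1),\qquad H_{\partial W}\ge H_{\partial\Omega}.$$
Mean curvatures refer to the outward normal. A positive mass theorem for the sphere should say that $\Omega$ is its own only fill-in.

**Known results.** Min-Oo [15] conjectured this for the hemisphere, with totally geodesic boundary. Hang and Wang [8] proved it for conformal metrics, and also when $\mathrm{Ric}\ge n-1$. Eichmair [5] proved it when $n=3$, $\mathrm{Ric}>0$, and the boundary is isoperimetric in the double. Brendle, Marques and Neves [3] then found counterexamples for all $n\ge3$ that are round near the equator. So rigidity also fails for caps close to the hemisphere, and the question became which caps are rigid.

For metrics close to the round one, rigidity of $B_r$ was proved by Brendle and Marques [2] for $\cos r\ge 2/\sqrt{n+3}$. Cox, Miao and Tam [4] enlarged this range, and Gong and Wei [6] reached all $r<\pi/2$.

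Much less is known without a closeness assumption. Following [6], let $r_{\rm glob}(n)$ be the supremum of the radii below which every fill-in metric on the cap is round. Zhang and Zhao [19] recently proved that sufficiently small caps are rigid among all oriented fill-ins. This settled a conjecture of Brendle and Marques recorded in [7]. The radius they state satisfies $\sin^2r=2^{-128n^2}/(n(n-1))$. Thus $0<r_{\rm glob}(n)<\pi/2$, and the value of $r_{\rm glob}(n)$ is listed as open in [6].

**New results.**

**Theorem 1.** *There are absolute constants $C_0,c_0>0$ with the following property. Let $n\ge3$ and $0<r<\pi/2$, with $\cos r\ge C_0n^{-c_0}$. Then every spin fill-in of $B_r$ is isometric to $B_r$.*

*More generally, let $\Omega\subset B_r$ be a compact smooth domain with connected complement. If $W$ is a fill-in of $\Omega$ and the glued manifold $W\cup(S^n\setminus\Omega)$ is spin, then $W$ is isometric to $\Omega$.*

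The first statement is a case of the second, because $S^{n-1}$ has a unique spin structure. Since the ball is spin, Theorem 1 and [3] determine the critical radius asymptotically.

**Corollary 2.** $\ \frac\pi2-\frac\pi2C_0n^{-c_0}\le r_{\rm glob}(n)<\frac\pi2$. *In particular $r_{\rm glob}(n)\to\pi/2$.*

So Min-Oo's conjecture holds for spin manifolds that are round on a boundary collar of width $\frac\pi2 C_0n^{-c_0}$. Together with [19], we also get $\inf_n r_{\rm glob}(n)>0$.

Theorem 1 is a positive mass theorem for a positive cosmological constant. Let $W$ be compact, connected and spin, with $R\ge n(n-1)$. Suppose $\partial W$ is a round sphere of radius $\varrho=\sin r$, with $r$ as above, and has constant mean curvature $H\ge0$. Then the Hawking mass
$$\tfrac12\varrho^{n-2}\Big(1-\varrho^2-\frac{\varrho^2H^2}{(n-1)^2}\Big)$$
is nonnegative, and it vanishes only for the cap. This is the $n$-dimensional form of the mass used in [5].

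We do not determine $r_{\rm glob}(n)$ for any fixed $n$, and we do not optimize $C_0$ or $c_0$. For small $n$, and for non-spin fill-ins, [19] remains the best result.

**Method.** Glue $W$ into the sphere to get a closed manifold $M$. A degree one map $y:M\to S^n$ produces a spinor $\alpha$ with $D\alpha+m\,c(y)\alpha=0$. This spinor satisfies a Witten-type identity weighted by the static potential $y^0$. The identity has an error term that measures the failure of $dy$ to match the frame defined by $\alpha$.

This defect satisfies a Dirac equation with a mass of order $ny^0$. It is therefore negligible for large $n$, provided that $y$ comes from harmonic coordinates and $|dy|\ll n$. On an arbitrary fill-in there is no such gradient bound. We create one by stretching the metric $n$ times, once for each coordinate, and only where that coordinate has large gradient. Each stretch gains weighted scalar curvature, and the gains pay for the errors introduced.

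The stretch is a variant of the Jang graph deformation of Schoen and Yau [17], written for Perelman's weighted scalar curvature [16]. Graphs are also used in [19], and Lipschitz constants are reduced one component at a time in [20]. The spinor argument builds on ideas of Witten [18] and Llarull [14], and on the spectral flow arguments of [1, 13].

## 2. Setting

Fix $0<\delta\le\frac1{20}$ and $0\le\eta\le1$. Until Section 7, $(M,g_0)$ is a smooth closed connected spin $n$-manifold with
$$R_{g_0}\ge n(n-1)-\eta$$
that contains an isometric copy of $\{x^0\le10\delta\}\subset S^n$. On this *round part*, $x$ denotes the inclusion into $S^n$, and $h=x^0$. On the rest of $M$ put $h=10\delta$. Let
$$M_+=\{h\ge\delta\},\qquad N=\{h\le9\delta\},\qquad N_+=\{2\delta\le h\le9\delta\}.$$

**Constants.** The letter $C$ denotes a positive constant at most $C'\delta^{-C'}$, with $C'$ absolute, and $c$ denotes the reciprocal of such a constant. These do not depend on $n$, $M$ or $\eta$. Put
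$$L=n^{1/8}.$$
We assume that $L$ is large compared with the finitely many constants $C$ that occur. This is guaranteed by a condition $20\delta\ge C_0n^{-c_0}$.

Norms of vector-valued functions and tensors are Euclidean (Hilbert–Schmidt) unless stated otherwise. Cutoff functions take values in $[0,1]$.

**Harmonic coordinates on the cap.** For the round Laplacian $\Delta_0$,
$$\Delta_0\big(f(h)x'\big)=\big((1-h^2)f''-(n+2)hf'-nf\big)x'.\tag{2.1}$$
This vanishes for $f(h)=\Phi(1-h^2)$ and $h>0$, where
$$\Phi(w)={}_2F_1\big(\tfrac12,\tfrac n2;\tfrac n2+1;w\big)=\sum_{k\ge0}\binom{2k}{k}4^{-k}\frac{n}{n+2k}\,w^k .$$
The coefficients are positive and at most those of $(1-w)^{-1/2}$. So on $\{|x'|^2\le1-\delta^2/4\}$, the radial map $x'\mapsto\Phi(|x'|^2)x'$ has differential $\ge I$. Its derivatives of order at most 3 are bounded by $C$ in operator norm.

Multiply this map by a cutoff in $x^0$ that equals $1$ for $x^0\ge\delta$ and $0$ for $x^0\le\delta/2$. We get $U:S^n\to\mathbb R^n$ with $\Delta_0U=0$ on $\{x^0\ge\delta\}$.

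Composing $U^{-1}$ with a smoothed radial retraction gives a smooth map $\Pi:\mathbb R^n\to\{x^0\ge4\delta\}\subset S^n$ with these properties:

* $\Pi\circ U=\mathrm{id}$ on $\{x^0\ge5\delta\}$;
* $\Pi$ maps the complement of the ball $U(\{x^0\ge5\delta\})$ into $\{x^0<5\delta\}$;
* $D\Pi$ and $D^2\Pi$ are bounded by $C$ in operator norm.

## 3. Stretching the metric

For a metric $g$ and a 1-form $X$, not necessarily closed, put
$$\mathcal R(g,X)=R_g+2\operatorname{div}X-|X|^2 .$$

Fix a smooth convex function $\tau(t)$ with $\tau=0$ for $t\le0$, $\tau=e^{-1/t}$ for small $t>0$, and $\dot\tau=1$ for $t\ge\frac12$. Put $\theta=e^{-\tau}$ and $\rho=\tanh\tau$. Then
$$\rho\le1-\theta^2\le\min(\dot\tau,2\rho),\qquad \dot\tau\le L\rho+n^{-6}1_{\{\tau>0\}}.\tag{3.1}$$
Indeed, $1-\theta^2\le2\tau\le2t\dot\tau$ for $t\ge0$. If $\dot\tau>L\rho$, then $t<\sqrt{2/L}$, and so $\dot\tau\le n^{-6}$.

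For $s>0$ let $t=\log(s/L)$. Define $\varphi(s)$ by $\varphi(s)=s$ for $s\le L$ and $d\log\varphi/dt=\theta^2$. Then
$$s\theta\le\varphi\le s,\qquad s\theta\le2L,\qquad \varphi\ge L\ \text{ for } s\ge L.$$
For $t\ge\frac12$, the product $s\theta$ is a constant $s_*$.

Given a function $u$, we evaluate all these quantities at $s=|\nabla u|$. Where $s>0$, let $\nu=\nabla u/s$, let $\Sigma$ be the level set of $u$, and let $\mathrm{II}$ be its second fundamental form. A subscript $\nu$ denotes differentiation along $\nu$. The foliation has lapse $1/s$, so
$$\nabla_\nu\nu=\nabla_\Sigma t,\qquad (\operatorname{div}\nu)_\nu=\Delta_\Sigma t-|d_\Sigma t|^2-|\mathrm{II}|^2-\mathrm{Ric}(\nu,\nu).\tag{3.2}$$

**Lemma 3.** *Let $g$ be a metric, $X$ a 1-form, and $K,b$ functions on $M$, all smooth, with $K\ge0$ and $K\not\equiv0$. Then there is a smooth $u$ with $|u|\le\max|b|$ such that*
$$\operatorname{div}F-X(F)=p,\qquad\text{where } F=\frac{\varphi(s)}s\nabla u,\quad p=K(u-b).\tag{3.3}$$

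*Proof.* The equation is elliptic because $\varphi'>0$. We use the continuity method, multiplying $b$ by a parameter in $[0,1]$. The strong maximum principle gives the bound on $u$ and the invertibility of the linearization. By standard quasilinear theory it remains to bound $s$. We argue as in Korevaar [10]. In this proof $C'$ may depend on all the data.

Put $P=p/\varphi$. Where $s>0$, equation (3.3) reads
$$H:=\operatorname{div}\nu-X(\nu)=P-\theta^2t_\nu.\tag{3.4}$$
Let $B>0$ be a constant, and suppose that $t\ge\frac12$ at a maximum point of $t+Bu$. There
$$d_\Sigma t=0,\qquad \Delta_\Sigma t\le0,\qquad t_\nu=-Bs,\qquad t_{\nu\nu}\le B^2s^2.$$
So (3.2) gives $\nabla_\nu\nu=0$ and $(\operatorname{div}\nu)_\nu\le C'$. Also $p_\nu\ge-C'$, because $K\ge0$. Differentiating (3.4) gives
$$(\operatorname{div}\nu)_\nu=(\nabla_\nu X)(\nu)+\frac{p_\nu}\varphi-P\theta^2t_\nu+2\theta^2t_\nu^2-\theta^2t_{\nu\nu}\ \ge\ s_*^2B^2-C'(1+B).$$
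This is impossible for large $B$. For such $B$ we conclude that $t\le\frac12+2B\max|b|$ everywhere. ∎

**Lemma 4.** *Let $u$ solve (3.3). On $\{s>L\}$ define*
$$\hat g=g+(\theta^{-2}-1)\,\nu^\flat\otimes\nu^\flat,\qquad \hat X=X+d_\Sigma\tau+\big((1-\theta^2)t_\nu-\rho P\big)\nu^\flat,$$
$$G=\dot\tau\,|dt|_{\hat g}^2+(1-\theta^2)|\mathrm{II}|^2 .$$
*Elsewhere put $\hat g=g$, $\hat X=X$ and $G=0$. These are smooth, and*
$$|du|_{\hat g}\le2L,\qquad |\hat X-X|_{\hat g}\le\dot\tau|dt|_{\hat g}+\frac{\rho|p|}L,\qquad \mathcal R(\hat g,\hat X)\ge\mathcal R(g,X)+cG+\frac{2\rho\,p_\nu}{\varphi}.$$

*Proof.* The first two bounds follow from $|\nu^\flat|_{\hat g}=\theta$ and (3.1). For the third, (3.2) and the Gauss equation give
$$\mathcal R(g,X)=R_\Sigma+2\operatorname{div}_\Sigma(X_\Sigma+d_\Sigma t)-|X_\Sigma+d_\Sigma t|^2-|d_\Sigma t|^2-|\mathrm{II}|^2-2H_\nu-H^2 ,$$
where $X_\Sigma$ is the tangential part of $X$.

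Apply the same formula to $(\hat g,\hat X)$. The level sets keep their metrics, and
$$\hat t=t-\tau,\qquad\hat\nu=\theta\nu,\qquad\widehat{\mathrm{II}}=\theta\,\mathrm{II},\qquad \hat H=\mu P-\theta t_\nu,$$
where $\mu=\theta(1+\rho)=\operatorname{sech}\tau$. The first three terms do not change. Hence
$$\mathcal R(\hat g,\hat X)-\mathcal R(g,X)=\dot\tau(2-\dot\tau)|d_\Sigma t|^2+(1-\theta^2)|\mathrm{II}|^2+\big[2H_\nu-2\theta\hat H_\nu+H^2-\hat H^2\big].$$
Now use (3.4) and the identities
$$P_\nu=\frac{p_\nu}\varphi-\theta^2t_\nu P,\qquad 1-\theta\mu=\rho,\qquad 1-\mu^2=\rho^2,\qquad \mu_\nu=-\mu\rho\dot\tau t_\nu.$$
The bracket becomes
$$\frac{2\rho p_\nu}{\varphi}+\big(\rho P+\theta\mu\dot\tau t_\nu\big)^2+\big(2\dot\tau-(1-\theta^2)-\mu^2\dot\tau^2\big)\theta^2t_\nu^2 .$$
By (3.1), the last coefficient is at least $\dot\tau(1-\mu^2\dot\tau)$, and $\sup\mu^2\dot\tau<1$. Since $|dt|^2_{\hat g}=|d_\Sigma t|^2+\theta^2t_\nu^2$, the lemma follows. ∎

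**The iteration.** Let $K$ be $n$ times a cutoff in $h$, with $K=n$ for $h\le8\delta$ and $K=0$ for $h\ge9\delta$. For $a=1,\dots,n$, let $b^a=U^a-\frac1n\Delta_0U^a$ on $N$. By (2.1), $|b^a|+|db^a|_{g_0}\le C$ there. Extend $b^a$ smoothly to $M$ with $|b^a|\le C$.

Start from $g_0$ and $X_0=0$. Given $(g_{a-1},X_{a-1})$, let $u^a$ solve (3.3) with $b=b^a$, and let $(g_a,X_a)$ be the pair given by Lemma 4. An index $a$ marks the quantities of this step. Since $g_{a-1}\ge g_0$, we have $|p^a|\le Cn$ and $p^a_\nu\ge Ks_a-Cn$.

From now on $g=g_n$, $X=X_n$ and $\mathcal R=\mathcal R(g,X)$. **Norms, derivatives and integrals refer to $g$ unless marked otherwise.** Put $u=(u^1,\dots,u^n)$, $p=(p^1,\dots,p^n)$, and
$$G=\sum_a G_a,\qquad \sigma=\sum_a\rho_a,\qquad \omega=\sum_a\dot\tau_a,\qquad Z=\{\sigma>0\},\qquad \mathcal G=\{\sigma\le\tfrac12\}.$$
By Lemma 4, $|du^a|\le2L$ for all $a$. Moreover, for a constant $C_1$ of type $C$,
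$$\mathcal P:=\mathcal R-n(n-1)+\eta+C_1\frac{n\sigma}L\ \ge\ cG+2K\sigma.\tag{3.5}$$
As $\sigma\le n$, this gives $\mathcal R\ge n^2/4$. By Cauchy–Schwarz and (3.1),
$$|d\sigma|\le\sum_a|d\tau_a|\le\sqrt{\omega G},\qquad |X_a|\le\sqrt{\omega G}+C\frac{n\sigma}L,\qquad \omega\le L\sigma+n^{-6}1_Z.\tag{3.6}$$

The tensor $g_0^{-1}-g^{-1}=\sum_a(1-\theta_a^2)\nu_a\otimes\nu_a$ is nonnegative, and its $g_0$-trace is at most $2\sigma$. So on the round part $x$ is 1-Lipschitz, and
$$0\le n-|dx|^2\le2\sigma.\tag{3.7}$$

**Lemma 5.** *On $\mathcal G$ we have $g_0\le g\le e^{4\sigma}g_0$ and $dV_{g_0}\le dV_g\le e\,dV_{g_0}$. There are smooth $j$ and $q$ with $\Delta u=p+\operatorname{div}j+q$ such that, on $\mathcal G$,*
$$|j|\le CL\sqrt n\,\sigma,\qquad |q|\le CL\sqrt n\Big(\sqrt{LG}+\frac{n\sigma}L\Big).$$
*On $\mathcal G\cap N$,*
$$|\nabla^2x+x\,g|\le C\big(\sigma+\sqrt{LG}\big),\qquad |\Delta x+nx|+|\Delta U-\Delta_0U|\le C\sqrt n\big(\sigma+\sqrt{LG}\big).$$

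*Proof.* On $\mathcal G$ we have $\sum_a\tau_a\le2\sigma\le1$ and $\omega\le L$. The first claim follows, and also $s_a\le CL$.

Take $j^a=\nabla u^a-F^a$. Then $|j^a|\le CL\sigma$, because $\theta_a\le\varphi(s_a)/s_a\le1$. Since $dV_g=\exp\big(\sum_{a'\ge a}\tau_{a'}\big)dV_{g_{a-1}}$, we have
$$q^a=\operatorname{div}F^a-p^a=\Big(X_{a-1}+\sum_{a'\ge a}d\tau_{a'}\Big)(F^a).$$
So (3.6) gives the bound on $q$.

By (3.2), $|\nabla\nu_a|\le|\mathrm{II}_a|+|d_\Sigma t_a|$ in the metric $g_{a-1}$. Hence on $\mathcal G$ the Levi-Civita connections of $g_a$ and $g_{a-1}$ differ by at most
$$C\big(|d\tau_a|+(1-\theta_a^2)|\nabla\nu_a|\big)\le C\sqrt{\dot\tau_aG_a}.$$
Summing over $a$, the connections of $g$ and $g_0$ differ by at most $C\sqrt{LG}$. The last two bounds now follow from three facts: $\nabla_0^2x=-x\,g_0$; the operator norms of $dU$ and $\nabla_0^2U$ are at most $C$; and the trace of $g_0^{-1}-g^{-1}$ is at most $2\sigma$. ∎

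**The map $y$.** Put $\xi=u-U$ on $N$. Let $\kappa$ be a cutoff in $h$ that equals $0$ for $h\le6\delta$ and $1$ for $h\ge7\delta$. Let $v=(1-\kappa)U+\kappa u$, and define
$$y=x\ \text{ on }\{h\le6\delta\},\qquad y=\Pi(v)\ \text{ on }\{h\ge5\delta\}.$$
Then $y:M\to S^n$ is smooth. Also $y^0\ge4\delta$ on $\{h\ge4\delta\}$, so $y$ has degree one.

Let $O=\{h\ge6\delta,\ y^0<5\delta\}$. Then $v=U(y)$ on $\{h\ge5\delta\}\setminus O$. Wherever the terms are defined,
$$|\xi|\le C\sqrt n,\qquad |y-x|\le C|\xi|,\qquad |d\xi|,\ |dv|,\ |dy|\le CL\sqrt n.\tag{3.8}$$

## 4. The spinor

Let $\mathbb S$ be the spinor bundle of $(M,g)$. Let $\mathsf b_0,\dots,\mathsf b_n$ be anticommuting Hermitian involutions of $\mathbb V=\mathbb C^{2^{\lceil n/2\rceil}}$. Put $E=\mathbb S\otimes\mathbb V$, with the trivial connection on $\mathbb V$.

* For even $n$, let $\gamma$ be Clifford multiplication and $c_k=\epsilon\otimes\mathsf b_k$. Here $\epsilon$ is the chirality operator of $\mathbb S$.
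* For odd $n$, let $\epsilon$ be a grading of $\mathbb V$ that anticommutes with all $\mathsf b_k$. Let $\gamma$ be Clifford multiplication tensored with $\epsilon$, and let $c_k=1\otimes\mathsf b_k$.

Write $\gamma_i=\gamma(e_i)$ for an orthonormal frame, and $c(z)=z^kc_k$ for $z\in\mathbb R^{n+1}$. Repeated indices are summed. The $\gamma_i$ are skew-adjoint with square $-1$. The $c_k$ are parallel and self-adjoint with square $1$. Any two distinct operators from this list anticommute.

Brackets denote the real part of the inner product, and $\|\cdot\|$ is the $L^2$ norm. Let $D=\gamma_i\nabla_i$. The Lichnerowicz formula and an integration by parts give
$$\|D\Psi\|^2=\big\|\nabla\Psi+\tfrac12X\otimes\Psi\big\|^2+\tfrac14\int\mathcal R|\Psi|^2.\tag{4.1}$$
In particular $\|D\Psi\|\ge\frac n4\|\Psi\|$.

**Lemma 6.** *The operator $D+m\,c(y)$ has a nontrivial kernel for some real $m$.*

*Proof.* In each parity we find a self-adjoint $D'$ that anticommutes with $c(y)$ and differs from $D$ by a bounded operator. Then $(D'+mc(y))^2=D'^2+m^2$. So for $|m|=m_0>\|D-D'\|$, the segment from $D+mc(y)$ to $D'+mc(y)$ consists of invertible operators.

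Let $n$ be even. The eigenbundles $\mathbb V_\pm$ of $y^k\mathsf b_k$ are the pullbacks of the half-spinor bundles of $S^n$. Let $D'=D_{\mathbb V_+}\oplus D_{\mathbb V_-}$, with the projected connections. The spectral flow of $D+mc(y)$ over $[-m_0,m_0]$ equals that of $D'+mc(y)$. The latter is the signature of $c(y)$ on $\ker D'$. By the index theorem (see [14] or [1, §5.1]), it equals
$$\operatorname{ind}D_{\mathbb V_+}-\operatorname{ind}D_{\mathbb V_-}=\pm2\deg y\ne0.$$

Let $n$ be odd. In the grading $\epsilon$ we have $D=\operatorname{diag}(D_{\mathbb S},-D_{\mathbb S})$ and $c(y)=\left(\begin{smallmatrix}0&\mathsf u^*\\ \mathsf u&0\end{smallmatrix}\right)$, where $\mathsf u$ is the pullback of the Bott unitary. Let $D'=\operatorname{diag}(D_{\mathbb S},-\mathsf uD_{\mathbb S}\mathsf u^*)$. By (4.1), $D'+mc(y)$ is invertible for all $m$. So the spectral flow of $D+mc(y)$ over $[0,m_0]$ equals that of the segment from $D$ to $D'$. This is $\pm\deg y\neq0$ (see [13] or [1, §5.2]). ∎

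Replacing all $c_k$ by $-c_k$ if necessary, we may write $m=n\lambda/2$ with $\lambda\ge\frac12$. Put $\mathcal D=D+mc(y)$, and fix $\alpha$ with
$$\mathcal D\alpha=0,\qquad\|\alpha\|=1.$$
Define
$$\beta=\lambda c(y)\alpha,\qquad A_i=\nabla_i\alpha-\tfrac12\gamma_i\beta,\qquad \tilde A=A+\tfrac12X\otimes\alpha,$$
$$T=c(\partial_iy)\gamma_i,\qquad \zeta^k=\big(\gamma(\nabla y^k)-c_k+y^kc(y)\big)\alpha\quad(0\le k\le n).$$
Then $\gamma_iA_i=0$ and $c_k\zeta^k=(T-n)\alpha$. Expanding the squares gives
$$|\zeta|^2=(|dy|^2+n)|\alpha|^2-2\langle T\alpha,\alpha\rangle=\sum_i\big|\big(c(\partial_iy)-\gamma_i\big)\alpha\big|^2.\tag{4.2}$$
For any function $f$, the Clifford relations give
$$\mathcal D\big(\gamma(\nabla f)\alpha\big)=-(\Delta f)\alpha-2\nabla_{\nabla f}\alpha,\qquad \mathcal D(c_k\alpha)=2my^k\alpha,\qquad \mathcal D\big(c(y)\alpha\big)=(2m-T)\alpha.\tag{4.3}$$
Combining these,
$$\mathcal D\zeta^k=-(\Delta y^k+ny^k)\alpha-y^kc_l\zeta^l-2A_{\nabla y^k}+(1-\lambda)\gamma(\nabla y^k)c(y)\alpha.\tag{4.4}$$

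The 1-form $J_i=\langle\gamma_i\alpha,c_0\alpha\rangle$ satisfies $|J|\le|\alpha|^2$ and $\operatorname{div}J=-n\lambda y^0|\alpha|^2$. So for every Lipschitz function $w$,
$$n\lambda\int w\,y^0|\alpha|^2=\int J(\nabla w).\tag{4.5}$$
Let $w_0=\min(\max(h,0),\delta)$. Taking $w=w_0$ gives $\int_{M_+}|\alpha|^2\le C/n$.

Pairing the last identity in (4.3) with $\alpha$ gives $n\lambda=\int\langle T\alpha,\alpha\rangle$. Since $T\le n$ off $M_+$ and $T\le CLn$ on $M_+$, we get $\lambda\le2$. In particular $|\nabla_z\alpha|\le|z|\,(|A|+|\alpha|)$ for every tangent vector $z$.

## 5. The defect is small compared with the energy

Define the energy
$$\mathcal E=\eta+\int_M\big(|\tilde A|^2+\mathcal P|\alpha|^2\big)+n\int_{\{h\le2\delta\}}|\zeta|^2+n^{-3}\int_Z|\alpha|^2 .$$
Most error terms will be bounded by the function
$$Y=\big(|A|+\sqrt{LG}\,|\alpha|\big)1_{\mathcal G}+\frac nL\min(\sigma,1)\,|\alpha| .$$

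**Lemma 7.** *The following estimates hold.*

1. $\int_M\sigma|\alpha|^2\le C\mathcal E/n$ *and* $\int_{M_+}\sigma|\alpha|^2\le CL\mathcal E/n^2$.
2. $\int_M|X||\alpha|^2\le C\mathcal E/L$ *and* $\int_{M_+}|X||\alpha|^2\le CL\mathcal E/n$.
3. $\int_MY^2\le Cn\mathcal E/L^2$ *and* $\int_{M_+}Y^2\le CL\mathcal E$.
4. $(\lambda-1)^2\le C\mathcal E/n^2$.
5. $\int_O|\alpha|^2\le C\|\zeta\|^2/n$.

*Proof.* (1) By (3.5), $\int G|\alpha|^2\le C\mathcal E$ and $\int_{\{h\le8\delta\}}\sigma|\alpha|^2\le\mathcal E/n$. Let $I=\int w_0^2\sigma|\alpha|^2$. Take $w=w_0\sigma$ in (4.5) and use (3.6):
$$\tfrac n2I\le C\mathcal E^{1/2}\big(LI+n^{-3}\mathcal E\big)^{1/2}+\mathcal E/n .$$
Hence $I\le CL\mathcal E/n^2$, which gives both bounds.

(2) This follows from (3.6), Cauchy–Schwarz and (1).

(3) By (3.6), $Y^2\le C\big(|\tilde A|^2+LG|\alpha|^2+n^2L^{-2}\sigma|\alpha|^2\big)$. Now use (1).

(4) Put $S=R_g-n(n-1)$. For any smooth $f$, integrating $\operatorname{div}X$ by parts gives
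$$\int f\Big(|A|^2+\frac S4|\alpha|^2\Big)=\int f\Big(|\tilde A|^2+\frac{\mathcal R-n(n-1)}4|\alpha|^2\Big)+\frac12\int\Big(X(\nabla f)|\alpha|^2+f\langle\gamma(X)\beta,\alpha\rangle\Big).\tag{5.1}$$
Take $f=1$. Since $|\nabla\alpha|^2=|A|^2+\frac1n|D\alpha|^2$, the Lichnerowicz formula shows that the left side is $\frac14n(n-1)(\lambda^2-1)$. By (3.5), (1) and (2), the right side is at most $C\mathcal E$ in absolute value. Finally, $(\lambda-1)^2\le|\lambda^2-1|$.

(5) In (4.5) take $w=\max(6\delta-y^0,0)$ on $\{h\ge6\delta\}$ and $w=0$ elsewhere. The left side is at least $cn\int_O|\alpha|^2$. Where $w>0$,
$$J(\nabla w)=-J(\nabla y^0)=-\big(1-(y^0)^2\big)|\alpha|^2-\langle\zeta^0,c_0\alpha\rangle\le|\zeta|^2.\qquad∎$$

**Proposition 8.** $\ \|\zeta\|^2\le C\mathcal E/L^2$ *and* $\int_Z|\alpha|^2\le Cn^2\mathcal E$.

*Proof.* Let $\chi$ be a cutoff in $\sigma$ that equals $1$ for $\sigma\le\frac14$ and $0$ for $\sigma\ge\frac12$. Then
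$$|\alpha|\le\frac{4L}nY\ \text{ on }\{\chi<1\};\qquad \sigma|\alpha|\le\frac LnY\ \text{ and }\ (|d\chi|+|X|)|\alpha|\le CY\ \text{ on }\mathcal G.\tag{5.2}$$
On $N$, let $\mathcal Z^k=\gamma(\nabla x^k)-c_k+x^kc(x)$ and $\bar\zeta^k=\mathcal Z^k\alpha$. Thus $\bar\zeta$ is $\zeta$ with $x$ in place of $y$, and it satisfies the analogue of (4.2). Also $\sum_k|\mathcal Z^k\Psi|^2\le4n|\Psi|^2$ for all $\Psi$. Put
$$\mathcal F=\int_M|\zeta|^2+\int_N|\bar\zeta|^2,\qquad \mathcal H=\frac1{n^2}\int_N\big(|d\xi|^2+n|\xi|^2\big)|\alpha|^2,\qquad \mathcal I=\int_{N_+}|\xi|^2|\alpha|^2 .$$
We derive a closed system of inequalities for these three numbers. Recall that $n=L^8$.

**Step 1: a Poincaré inequality on the round part.** On $N$ we have $\Delta_0h=-nh$, and $h$ increases across $\partial N$. Hence, for Lipschitz $w$,
$$n\int_Nhw^2\,dV_{g_0}\le2\int_N|w||dw|_{g_0}\,dV_{g_0}.$$
Multiply $w$ by a cutoff $\psi(h)$ that equals $0$ for $h\le\delta$ and $1$ for $h\ge2\delta$. By Lemma 5, every Lipschitz $w$ that vanishes off $\mathcal G$ satisfies
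$$\int_{N_+}w^2\le\frac C{n^2}\int_{N\cap M_+}\big(|dw|^2+w^2\big).\tag{5.3}$$

First take $w=\chi|\xi||\alpha|$. Then $|dw|\le(|d\xi|+|\xi|)|\alpha|+C\sqrt n\,Y$. On $\{\chi<1\}$ we have $|\xi|^2|\alpha|^2\le CL^2Y^2/n$. So Lemma 7(3) gives
$$\mathcal I\le C\mathcal H+CL^{-5}\mathcal E.\tag{5.4}$$

Next take $w=\chi|\bar\zeta|$. From $[\mathcal Z^k,\gamma_ic(x)]=-2(\partial_ix^k)c(x)$ we get
$$\nabla_i\bar\zeta^k=\gamma\big(\nabla_i\nabla x^k+x^ke_i\big)\alpha+x^k\big(c(\partial_ix)-\gamma_i\big)\alpha+\tfrac12\gamma_ic(x)\bar\zeta^k+\mathcal Z^k\Big(A_i+\tfrac12\gamma_ic(\lambda y-x)\alpha\Big).$$
Use this with $e_i$ in the direction of $\nabla w$. By Lemma 5 and (5.2),
$$|dw|\le C|\bar\zeta|+C\sqrt n\,\big(Y+|\lambda-1||\alpha|+|\xi||\alpha|1_{N_+}\big).$$
On $\{\chi<1\}$ we have $|\bar\zeta|^2\le CL^2Y^2/n$. On $\{h\le2\delta\}$ we have $\bar\zeta=\zeta$, which is controlled by $\mathcal E$. Therefore
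$$\int_N|\bar\zeta|^2\le Cn^{-2}\mathcal F+C\mathcal I+CL^{-5}\mathcal E.\tag{5.5}$$

**Step 2: the estimate for $\mathcal H$.** On $\{h\le8\delta\}$ we have $p=n\xi+\Delta_0U$. So Lemma 5 gives $\Delta\xi=n\xi+\operatorname{div}j+q'$ there, where on $\mathcal G$
$$|j||\alpha|\le CY,\qquad |q'||\alpha|\le CL\sqrt n\,Y.$$
Let $w$ be $\chi|\alpha|$ times a cutoff in $h$ that equals $1$ for $h\le7\delta$ and $0$ for $h\ge8\delta$. Then $|dw|\le C(|\alpha|+Y)$. Testing the equation with $w^2\xi$ gives
$$\int w^2\big(|d\xi|^2+n|\xi|^2\big)\le C\int\Big(|\xi|^2|dw|^2+w^2|j|^2+\frac{w^2|q'|^2}n\Big)\le Cn\mathcal H+Cn\int_MY^2 .$$
On $\{\chi<1\}$, (3.8) and (5.2) give $(|d\xi|^2+n|\xi|^2)|\alpha|^2\le CL^2Y^2$.

It remains to treat $\{7\delta\le h\le9\delta\}$. Off $O$ we have $\xi=U(y)-U(x)$ there, so
$$|d\xi|\le C|dy-dx|+C\sqrt n\,|\xi|.$$
By (4.2), $|dy-dx||\alpha|\le|\zeta|+|\bar\zeta|$. On $O$ we have $|y-x|\ge\delta$, so $|\xi|\ge c$ and $|d\xi|\le CL\sqrt n\,|\xi|$. In both cases
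$$|d\xi||\alpha|\le C\big(|\zeta|+|\bar\zeta|\big)+CL\sqrt n\,|\xi||\alpha| .$$
Add the three contributions, divide by $n^2$, and absorb $C\mathcal H/n$:
$$\mathcal H\le Cn^{-2}\mathcal F+CL^{-6}\mathcal I+CL^{-2}\mathcal E.\tag{5.6}$$

**Step 3: $y$ almost solves $\Delta y=-ny$.** Put
$$\Xi=L\sqrt n\,\big(Y+|\zeta|+|\lambda-1||\alpha|\big)+L^2n|\alpha|1_O+\big(n|\xi|+|d\xi|\big)|\alpha|1_{N_+}.$$
We claim that $\Delta y+ny=\operatorname{div}j_1+q_1$, where on $\mathcal G\cap M_+$
$$|j_1|\le CL\sqrt n\,\sigma+C|\xi|1_{N_+},\qquad |q_1||\alpha|\le C\,\Xi.\tag{5.7}$$
On $\{h\le6\delta\}$ this holds with $j_1=0$, by Lemma 5.

On $\{h\ge5\delta\}$ we have $\Delta v=\operatorname{div}j_0+q_0$, with
$$j_0=\kappa j+\xi\nabla\kappa,\qquad q_0=(1-\kappa)\Delta U+\kappa(K\xi+q)+\langle\nabla\kappa,\nabla\xi-j\rangle .$$
Take $j_1=D\Pi(j_0)$. By the chain rule,
$$q_1=D\Pi(q_0)-D^2\Pi(\partial_iv,j_{0,i})+\big[D^2\Pi(\partial_iv,\partial_iv)+ny\big].$$
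The first two terms satisfy (5.7) by Lemma 5, (3.8) and (5.2), because $\Delta_0U=0$ here. On $O$ the bracket is at most $CL^2n$.

Off $O$, choose the frame so that $\partial_iy=\varsigma_i\varepsilon_i$, with $\varsigma_i\ge0$ and $\varepsilon_i$ orthonormal in $T_yS^n$. Applying $\Delta_0$ to $\Pi\circ U=\mathrm{id}$ gives $\sum_iD^2\Pi(dU\varepsilon_i,dU\varepsilon_i)=-ny$. So the bracket is at most $C\sum_i|\varsigma_i^2-1|$. By (4.2), $\sum_i(\varsigma_i-1)^2|\alpha|^2\le|\zeta|^2$. Hence
$$\sum_i|\varsigma_i^2-1|\,|\alpha|\le\big(|dy|+\sqrt n\big)|\zeta|\le CL\sqrt n\,|\zeta|.$$
This proves (5.7).

**Step 4: the mass term.** Let $\mathcal D'=\mathcal D+m\max(\delta-y^0,0)\,c_0$. This operator is self-adjoint and equals $\mathcal D$ on $M_+$. Since $c_0$ anticommutes with $D$,
$$\int\langle\mathcal D'\Psi,c_0\Psi\rangle=m\int\max(y^0,\delta)|\Psi|^2\ge cn\|\Psi\|^2 .$$
So $\mathcal D'$ is invertible.

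With $\psi$ as in Step 1, put $\zeta'=\chi\psi\zeta$ and solve $\mathcal D'\Psi^k=\zeta'^k$ for each $k$. By the last inequality and (4.1),
$$n\|\Psi\|+\big\|\nabla\Psi+\tfrac12X\otimes\Psi\big\|\le C\|\zeta'\|.\tag{5.8}$$
By (4.4), (5.7), (3.8) and (5.2),
$$\big|\mathcal D\zeta'+\operatorname{div}(\chi\psi j_1)\,\alpha\big|\le C\,\Xi\,1_{\mathcal G\cap M_+}.$$
Insert this into $\|\zeta'\|^2=\int\langle\Psi^k,\mathcal D\zeta'^k\rangle$. Integrate the divergence by parts, using
$$d\langle\Psi^k,\alpha\rangle=\big\langle\nabla\Psi^k+\tfrac12X\otimes\Psi^k,\alpha\big\rangle+\big\langle\Psi^k,\nabla\alpha-\tfrac12X\otimes\alpha\big\rangle .$$
The second summand contributes at most $C|\Psi||j_1|(Y+|\alpha|)\le C|\Psi|\,\Xi$ to the integrand. So (5.8) gives
$$\|\zeta'\|^2\le C\int_{\mathcal G\cap M_+}\big(|j_1|^2|\alpha|^2+n^{-2}\,\Xi^2\big).$$
On $\mathcal G\cap M_+$ we have $|j_1|^2|\alpha|^2\le CL^4Y^2/n+C|\xi|^2|\alpha|^21_{N_+}$. On $\{\chi<1\}$ we have $|\zeta|^2\le CL^4Y^2/n$. Also $\int_{\{h\le2\delta\}}|\zeta|^2\le\mathcal E/n$. By Lemma 7(3)–(5) and (5.5), we obtain
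$$\mathcal F\le CL^{-4}\mathcal F+C\mathcal I+C\mathcal H+CL^{-3}\mathcal E.\tag{5.9}$$

**Step 5: conclusion.** Inequalities (5.4) and (5.6) give $\mathcal I+\mathcal H\le Cn^{-2}\mathcal F+CL^{-2}\mathcal E$. Then (5.9) gives
$$\mathcal F+\mathcal I+\mathcal H\le CL^{-2}\mathcal E .$$
This proves the first assertion.

At a point of $Z\cap\mathcal G$, some $|du^a|$ is at least $L/3$. If the point lies in $N$, then $|d\xi|\ge1$. If it lies outside $N\cup O$, then $u=U(y)$. In that case $dy$ has a singular value at least $2$, so $|\zeta|\ge|\alpha|$. Therefore
$$\int_Z|\alpha|^2\le2\int\sigma|\alpha|^2+n^2\mathcal H+\int_O|\alpha|^2+\|\zeta\|^2\le Cn^2\mathcal E.\qquad∎$$

## 6. The mass identity

Put $\Lambda=\frac12(1+\lambda^2)$ and
$$\Theta_i=\big(\lambda c(\partial_iy)-\Lambda\gamma_i\big)\alpha,\qquad\vartheta=\gamma_i\Theta_i=(n\Lambda-\lambda T)\alpha,$$
$$\ell=\langle\vartheta,\alpha\rangle,\qquad Q_i=\langle\Theta_i+\gamma_i\vartheta,c_0\alpha\rangle .$$

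**Lemma 9.** *For every smooth function $f=f(y^0)$,*
$$\int f\Big(|A|^2+\frac S4|\alpha|^2\Big)+\frac{n-1}2\int(f-y^0f')\,\ell=-\frac1\lambda\int f'\langle A_i,c_0\Theta_i\rangle-\frac1{2\lambda}\int f''\,Q(\nabla y^0).\tag{6.1}$$
*On $\{h\le4\delta\}$ we have $|Q(\nabla y^0)|\le\ell$ and*
$$\tfrac14|\zeta|^2\le\ell\le|\zeta|^2+\big(2\sigma+n(\lambda-1)^2\big)|\alpha|^2.\tag{6.2}$$

*Proof.* Let $B_i=\nabla_i\beta-\frac12\gamma_i\alpha$. Differentiating $\beta=\lambda c(y)\alpha$ gives
$$B_i=\Theta_i+\lambda c(y)A_i,\qquad D\beta+\tfrac n2\alpha=\gamma_iB_i=\vartheta.$$
Recall that $D\alpha=-\frac n2\beta$. The formula $\nabla_i\nabla_i=-D^2+R_g/4$ then yields
$$\nabla_iA_i=\tfrac S4\alpha+\tfrac{n-1}2\vartheta,\qquad \nabla_i(B_i+\gamma_i\vartheta)=\tfrac S4\beta .$$
Let $V_i=\langle A_i,\alpha\rangle$. Using $\gamma_iA_i=0$ and $\gamma_i(B_i+\gamma_i\vartheta)=(1-n)\vartheta$, we find
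$$\operatorname{div}V=|A|^2+\tfrac S4|\alpha|^2+\tfrac{n-1}2\ell,$$
$$\nabla_i\langle A_i,c_0\beta\rangle=\tfrac S4\lambda y^0|\alpha|^2+\langle A_i,c_0B_i\rangle+\tfrac{n-1}2\langle\vartheta,c_0\beta\rangle,$$
$$\nabla_i\langle B_i+\gamma_i\vartheta,c_0\alpha\rangle=\tfrac S4\lambda y^0|\alpha|^2+\langle A_i,c_0B_i\rangle-\tfrac{n-1}2\langle\vartheta,c_0\beta\rangle .$$
The last two vector fields add up to $2\lambda y^0V+Q$. Hence
$$\operatorname{div}\Big(y^0V+\frac Q{2\lambda}\Big)=y^0\Big(|A|^2+\frac S4|\alpha|^2\Big)+\frac1\lambda\langle A_i,c_0\Theta_i\rangle .$$
Now (6.1) follows by integrating the divergence of $(f-y^0f')V+f'\cdot\big(y^0V+\frac Q{2\lambda}\big)$.

By (4.2),
$$\ell=\tfrac\lambda2|\zeta|^2+\tfrac\lambda2\big(n-|dy|^2\big)|\alpha|^2+\tfrac n2(\lambda-1)^2|\alpha|^2.$$
On $\{h\le4\delta\}$ we have $y=x$, so (3.7) gives (6.2).

On the same set $y$ is 1-Lipschitz and $\Lambda\ge\lambda$. So the self-adjoint operators $\mathsf P_i=\Lambda-\lambda c(\partial_iy)\gamma_i$ (no sum) are nonnegative, and $\ell=\sum_i\langle\mathsf P_i\alpha,\alpha\rangle$. Choose $e_1$ parallel to $\nabla y^0$. Then
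$$Q_1=\sum_{i>1}\langle\gamma_1\mathsf P_i\alpha,c_0\alpha\rangle.$$
For $i>1$ we have $\partial_iy^0=0$, so $\mathsf P_i$ commutes with both $c_0$ and $\gamma_1$. The $i$-th term is therefore at most $|\mathsf P_i^{1/2}\alpha|^2$ in absolute value. Thus $|Q(\nabla y^0)|\le|Q_1|\le\ell$. ∎

**Proposition 10.** $\ \mathcal E\le C\eta$.

*Proof.* Choose a smooth convex $f$ with $f(t)=3\delta$ for $t\le2\delta$, $f(t)=t$ for $t\ge4\delta$, and $f''\le C$. Then $f\ge3\delta$. The function $f-tf'$ is nonnegative, equals $3\delta$ for $t\le2\delta$, and vanishes for $t\ge4\delta$. We estimate the four terms of (6.1).

*First term.* We have $|\nabla f|\le CL\sqrt n\,1_{M_+}$. By (5.1), (3.5) and Lemma 7(1)–(2), this term is at least
$$c\int\big(|\tilde A|^2+\mathcal P|\alpha|^2\big)-C\eta-C\mathcal E/L .$$

*Second term.* By (6.2), it is at least $cn\int_{\{h\le2\delta\}}|\zeta|^2$.

*Third term.* By (4.2), $|\Theta|\le2|\zeta|+\sqrt n\,(\lambda-1)^2|\alpha|$. So $|\Theta|\le CL\sqrt n\,|\alpha|$ pointwise. By Proposition 8 and Lemma 7(4), $\|\Theta\|^2\le C\mathcal E/L^2$. As $f'$ is supported in $M_+$, this term is at most
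$$C\|\tilde A\|\,\|\Theta\|+CL\sqrt n\int_{M_+}|X||\alpha|^2\le C\mathcal E/L .$$

*Fourth term.* By Lemma 9, it is at most $C\int_{\{2\delta\le h\le4\delta\}}\ell$. By (6.2), Lemma 7 and Proposition 8, this is at most $C\mathcal E/L^2$.

Finally, $n^{-3}\int_Z|\alpha|^2\le C\mathcal E/n$ by Proposition 8. Altogether $\mathcal E\le C\eta+C\mathcal E/L$. Since $L$ is large, the last term can be absorbed. ∎

## 7. Proof of Theorem 1

We use two known results.

**Gluing** ([3, Theorem 5]; for the $C^0$ statement see [9, Appendix]). Let $g'$ and $g''$ be smooth metrics on a compact manifold that agree at every boundary point, with $H_{g'}>H_{g''}$. Let $\eta>0$, and fix a neighbourhood of the boundary. Then there is a smooth metric, as $C^0$-close to $g'$ as we wish, with these properties:

* it equals $g'$ outside the neighbourhood and $g''$ near the boundary;
* its scalar curvature is at least $\min(R_{g'},R_{g''})-\eta$ at each point.

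**Lipschitz rigidity** (Lee and Tam [12]). Let $\bar g$ be a continuous metric on a closed connected spin $n$-manifold. Suppose $\bar g$ is a uniform limit of smooth metrics with $R\ge n(n-1)$. Then every 1-Lipschitz map of nonzero degree from this manifold to $S^n$ is a distance isometry.

Let $\delta=\frac1{20}\cos r$. The hypothesis $\cos r\ge C_0n^{-c_0}$ is then the standing assumption of Section 2. From now on $n$ and $\delta$ are fixed.

**Smoothing.** Form $M=W\cup(S^n\setminus\Omega)$ using normal collars, and let $\bar g$ be the resulting continuous metric. A $C^\infty$-small conformal change on $W$, with factor $1$ on $\partial W$, makes the mean curvature inequality strict. Apply the gluing theorem, taking for $g''$ the round metric continued across $\partial W$.

This gives a sequence $\eta\to0$ and smooth metrics $g_0\to\bar g$, converging uniformly. Each is round on $S^n\setminus\Omega$ and has $R_{g_0}\ge n(n-1)-\eta$. After rescaling by factors tending to $1$, they show that $\bar g$ satisfies the hypothesis of Lee and Tam.

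Apply Sections 3–6 to each $g_0$. By Proposition 10, $\mathcal E\to0$. Hence $\|Y\|$, $\|\zeta\|$ and $\int\sigma|\alpha|^2$ all tend to $0$.

**The limit of $|\alpha|$.** Let $w=\chi|\alpha|$. This function is supported in $\mathcal G$, where $g$ and $\bar g$ are uniformly comparable. It satisfies $\|w\|\to1$ and $|dw|\le w+CY$. By (3.8), both $w$ and $wy$ are bounded in $H^1(M,\bar g)$. Pass to a subsequence along which both converge weakly in $H^1$, strongly in $L^2$, and almost everywhere.

The limit $w_\infty$ is nonnegative and not identically zero, and $|dw_\infty|_{\bar g}\le Cw_\infty$. So $\log(w_\infty+\varepsilon)$ is Lipschitz uniformly in $\varepsilon>0$. It follows that $w_\infty$ is positive and Lipschitz.

**The limit of $y$.** Since $w_\infty>0$, the maps $y$ converge almost everywhere to some $y_\infty\in H^1(M,S^n)$. Moreover,
$$w\,dy=d(wy)-y\,dw\rightharpoonup w_\infty\,dy_\infty\quad\text{weakly in }L^2 .$$
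For any continuous vector field $z$, (4.2) and Lemma 5 give
$$w\,|dy(z)|\le\big(w+\chi|\zeta|\big)\,e^{2\sigma}|z|_{g_0}.$$
The right side converges in $L^2$ to $w_\infty|z|_{\bar g}$. Hence $|dy_\infty(z)|\le|z|_{\bar g}$ almost everywhere, so $y_\infty$ is 1-Lipschitz.

**Conclusion.** We have $y_\infty=x$ on $\{h\le6\delta\}$ and $y_\infty^0\ge4\delta$ elsewhere. So $y_\infty$ has degree one. By the theorem of Lee and Tam, $y_\infty:(M,\bar g)\to S^n$ is a distance isometry.

By the Myers–Steenrod theorem [11, Ch. IV], $y_\infty$ is a Riemannian isometry wherever $\bar g$ is smooth. It is the identity on an open subset of the connected set $S^n\setminus\Omega$, and hence on all of that set. Therefore it maps $W$ isometrically onto $\Omega$. ∎
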